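\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bu}{\mathbf u}
\newcommand{\tu}{\widetilde{\mathbf u}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\tn}{\widetilde{\mathbf n}}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
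\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Generic regularity for a singular cooperative system]
{Generic regularity of the free boundary for a singular cooperative system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andersson, Shahgholian, Uraltseva, and Weiss introduced the vectorial obstacle problem
\[
\Delta\bu=\frac{\bu}{|\bu|}\chi_{\{|\bu|>0\}},\qquad \bu:\Omega\subset\R^n\longrightarrow\R^m,
\]
whose components model concentrations. We prove the analogue of Schaeffer's conjecture for this system, for all $n,m\ge2$. For an open and dense set of positive boundary data, and almost surely for suitable random positive data, the entire free boundary is a real analytic hypersurface. The same holds for data in any acute cone. A condition on the range of the data is necessary: when $n>m$, singular points persist on an open set of sign-changing data. The proof does not use ordered families of solutions. It rests on a dichotomy at singular points, obtained by comparing the angle between two touching phases with the fourth root of the flatness, and on a monotonicity formula for differences of solutions.
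\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Andersson, Shahgholian, Uraltseva, and Weiss \cite{ASUW15} initiated the study of the singular cooperative system
\begin{equation}\label{eq:system}
\Delta\bu=\cN(\bu):=\frac{\bu}{|\bu|}\chi_{\{|\bu|>0\}}\quad\text{in }\Omega\subset\R^n,
\qquad \bu:\Omega\longrightarrow\R^m .
\end{equation}
Its solutions are the minimizers of $\int(|D\bu|^2+2|\bu|)$, and their components represent concentrations of reactants. It was shown in \cite{ASUW15} that the free boundary $\partial\{\bu\ne0\}\cap\Omega$ is of class $C^{1,\alpha}$ near its regular points, and Fotouhi and Koch \cite{FK24} proved that it is analytic there. Recently Du, Tang, and Wang \cite{DTW26} obtained the optimal $W^{2,\infty}_{\rm loc}$ regularity of solutions and proposed it as a basis for the finer study of the free boundary.

The free boundary need not consist of regular points. For unit vectors $\nu\in\R^n$ and $\be_\pm\in\R^m$, the \emph{two-plane solution}
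\begin{equation}\label{eq:two-plane}
\bU(x)=\tfrac12(x\cdot\nu)_+^2\,\be_++\tfrac12(x\cdot\nu)_-^2\,\be_-
\end{equation}
has a whole hyperplane of singular points. Smoothness of the entire free boundary can therefore be expected only for typical data. In the scalar case this is a conjecture of Schaeffer \cite{Sch74}, which is stated in \cite{FRS20} as follows.
\begin{center}
\begin{minipage}{0.88\textwidth}\centering
\emph{``Generically, free boundaries in the obstacle problem have no singular points.''}
\end{minipage}
\end{center}
The purpose of this paper is to prove this statement for \eqref{eq:system} with positive data, and to disprove it for sign-changing data when $n>m$.

We first recall the classical obstacle problem, which is the case $m=1$, $u\ge0$. Caffarelli \cite{Caf77,Caf98} divided the free boundary into regular and singular points, and Schaeffer \cite{Sch77} constructed examples of the latter. The singular set was analyzed in \cite{Wei99,Mon03,FS19}. The conjecture was proved by Monneau \cite{Mon03} for $n=2$, by Figalli, Ros-Oton, and Serra \cite{FRS20} for $n\le4$, and by Kim \cite{Kim26} for $n=5$. See \cite{FT23} for the thin obstacle problem. These works follow a monotone one-parameter family and measure how fast it removes a singular point.

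Several new difficulties appear for the system. Two phases may touch with different directions $\be_+\ne\be_-$. The sign that makes the monotonicity formulas of \cite{Mon03,FS19} work is lost, see \eqref{eq:monneau}. Moreover, the linearization at \eqref{eq:two-plane} is not a single problem. It is the Signorini problem when the angle between $\be_\pm$ is very small compared with a power of the distance to $\bU$, and a Dirichlet problem in the opposite case. We know of no earlier generic regularity result for \eqref{eq:system} with $m\ge2$, even in the plane.

\subsection{The main results}

Let $\Omega$ be a bounded smooth domain, and let $\bu^{\bg}$ be the solution with boundary values $\bg$. We write $\bu_{x,r}(y)=r^{-2}\bu(x+ry)$. At a free boundary point $x$ with $D\bu(x)=0$, a blow-up is a limit of $\bu_{x,r_j}$ with $r_j\to0$. Such a point is \emph{regular} if some blow-up is a half-space solution $\frac12(y\cdot\nu)_+^2\be$, and \emph{singular} otherwise.

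A nonempty open convex cone $K\subset\R^m$ is \emph{acute} if $\xi\cdot\eta>0$ for all $\xi,\eta\in K$. The main example is $K=(0,\infty)^m$. For $K$-valued data, $D\bu$ vanishes at every zero of $\bu$, so every free boundary point is regular or singular.

\begin{theorem}[Generic regularity]\label{thm:main}
Let $n,m\ge2$ and let $K\subset\R^m$ be an acute cone.

\emph{(i)} For $1\le k\le\infty$, the set of $\bg\in C^k(\partial\Omega;K)$ such that $\bu^{\bg}$ has no singular points is open and dense. For these data the free boundary is a compact real analytic hypersurface, possibly empty.

\emph{(ii)} Let $\bg,\bh_1,\bh_2,\ldots\in C^1(\partial\Omega;\R^m)$, where $\sum_j\|\bh_j\|_{C^1}<\infty$ and the $\bh_j$ span a dense subspace of $H^{1/2}(\partial\Omega;\R^m)$. Suppose that $\bg^\tau=\bg+\sum_j\tau_j\bh_j$ is $K$-valued for every $\tau\in I:=[-1,1]^{\mathbb N}$. Then, for almost every $\tau$ with respect to the product of the uniform probability measures, the solution $\bu^\tau$ with boundary values $\bg^\tau$ has no singular points.
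\end{theorem}

\begin{theorem}[Stable singularities]\label{thm:stable}
Let $n>m\ge2$. There are a ball $B_R$ and a nonempty open subset of $C^2(\partial B_R;\R^m)$ such that $\bu^{\bg}$ has a singular point for every $\bg$ in this subset.
\end{theorem}

\begin{remark}
The proof of Theorem~\ref{thm:main} remains valid for $m=1$, where the angle vanishes and most of Section~\ref{sec:dichotomy} is unnecessary. Our notion of genericity is that of prevalence \cite{HSY92}. Unlike \cite{FRS20,Kim26}, we make no assertion about a prescribed one-parameter family.
\end{remark}

\begin{remark}
We do not claim that the right angle is the largest admissible aperture of $K$. We also do not decide the case of unrestricted data when $m\ge n$.
\end{remark}

\subsection{Proof strategy and organization}

Suppose that two solutions have singular points at distance $r$, with nearly the same blow-ups. Their difference $\bw$ is then very small on a ball of radius $r$. If we can bound $\bw$ from below by the difference of the data, the data must be close, and a covering argument shows that singular data form a null set. The lower bound is needed only along a finite-dimensional space of perturbations, but this space must be large enough.

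Theorem~\ref{thm:dichotomy} shows that there are two kinds of singular points. At a \emph{transparent} point, one component of $\bw$ is asymptotically harmonic. This gives $n+1$ perturbations that vanish at most to first order, up to a small loss. At a \emph{flat} point, the solution agrees with a two-plane solution up to every order less than three. There we construct a monotonicity formula (Proposition~\ref{prop:mono}) that gives $2n+2m-2$ perturbations vanishing at most to second order, one of which vanishes at most to first order. Both counts are sufficient.

The dichotomy is governed by the ratio $\theta^4/\eps$, where $\eps$ is the distance to the nearest two-plane solution and $\theta=|\be_+-\be_-|$. While the ratio is bounded below, the Weiss energy decays geometrically. This is where acuteness is essential. The monotonicity formula shows that this regime cannot be left. If the ratio tends to zero, the Signorini problem decides between the two alternatives.

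The projection of scale profiles onto finitely many functions on the sphere, with exact ordinary differential equations for the coefficients, follows \cite{DTW26}. We choose functions that vanish on the equator, and combine their equations with the energy inequality in the manner of the S-lemma \cite{PT07}. We also borrow the second blow-up from \cite{FS19}, energy decay and three-annulus arguments from \cite{Wei99,Sim83}, the Sard-type covering from \cite{FRS20}, the differentiation of variational inequalities from \cite{Mig76}, and the duality proof of Runge approximation from \cite{Lax56}.

Section~\ref{sec:prelim} contains the basic facts and the linearization. Section~\ref{sec:mono} proves the monotonicity formula, and Section~\ref{sec:dichotomy} proves the dichotomy. Theorems~\ref{thm:main} and~\ref{thm:stable} are proved in Sections~\ref{sec:generic} and~\ref{sec:stable}.

\section{Cone-valued solutions and their variations}\label{sec:prelim}

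This section lists the results that we quote, classifies the blow-ups that occur here, and studies the derivative of the solution with respect to its data.

\subsection{Notation and known results}

We write $x=(x',x_n)$, $\Pi=\{x_n=0\}$, $\Sp=\partial B_1$, and $\Sp_\pm=\Sp\cap\{\pm x_n>0\}$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Sp)$. For $\ell\in\{1,2\}$, the \emph{profile} of a map $\bw$ is
\[
\bA(t,\omega)=e^{\ell t}\bw(e^{-t}\omega),\qquad\text{and}\qquad H(t)=\|\bA(t)\|^2 .
\]
Put $\lambda=n-2+2\ell$ and $L=-\Delta_{\Sp}-\ell(\ell+n-2)$, and let $\cB$ be the quadratic form of $L$. Then
\begin{equation}\label{eq:cylinder}
\bA''-\lambda\bA'-L\bA=e^{(\ell-2)t}(\Delta\bw)(e^{-t}\omega).
\end{equation}
Unless stated otherwise, $\ell=2$. We denote by $\cU$ the set of solutions \eqref{eq:two-plane}, by $\cP$ the set of nonnegative quadratic forms $p$ with $\Delta p=1$, and by $\cY$ the space of harmonic quadratic forms that are even in $x_n$. A nonzero element of $\cY$ does not vanish on any open subset of $\Pi$.

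We use the following results, together with the regularity theorems of \cite{ASUW15,FK24} recalled above.

\smallskip\noindent(R1) \cite{DTW26} Solutions in $B_2$ satisfy $\|D^2\bu\|_{L^\infty(B_{1})}\le C_n(1+\|\bu\|_{L^\infty(B_2)})$.

\smallskip\noindent(R2) \cite{ASUW15} If $x\in\overline{\{\bu\ne0\}}$ and $B_r(x)\subset\Omega$, then $\sup_{B_r(x)}|\bu|\ge r^2/(2n)$. The Weiss energy
\[
W(\bu,x,r)=\int_{B_1}\bigl(|D\bu_{x,r}|^2+2|\bu_{x,r}|\bigr)-2\|\bu_{x,r}\|^2
\]
satisfies $\frac d{dt}W(\bu,0,e^{-t})=-2\|\bA'\|^2$, where $\bA$ is the profile of $\bu$. Blow-ups are nonzero solutions, homogeneous of degree two. Such a solution has energy $\int_{B_1}|\bu|\ge\alpha_n/2$, where $\alpha_n=\int_{B_1}x_n^2/2$, with equality only for half-space solutions.

\smallskip\noindent(R3) \cite{Caf98} A nonzero $2$-homogeneous solution of the classical obstacle problem is a half-space solution or belongs to $\cP$.

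\smallskip\noindent(R4) Let $h\not\equiv0$ be an even solution of the Signorini problem in $B_1$, that is, $\Delta h\le0$, $\Delta h=0$ off $\Pi$, $h\ge0$ on $\Pi$, and $h\Delta h=0$. Then $\log H$ is convex. If it is affine on an interval, $h$ is homogeneous on the corresponding annulus \cite{ACS08}. The degree of homogeneity cannot belong to $(2,3)$ \cite[Theorem~1]{FrS24}.

\smallskip
For solutions $\bu,\tu$ we write $\bn=\cN(\bu)$ and $\tn=\cN(\tu)$. Their difference $\bw$ satisfies
\begin{equation}\label{eq:kato}
\bw\cdot\Delta\bw=(|\bu|+|\tu|)(1-\bn\cdot\tn)\ge0,
\qquad \Delta|\bw|\ge\cN(\bw)\cdot\Delta\bw\ge0 .
\end{equation}
In particular, $\bg\mapsto\bu^{\bg}$ is $1$-Lipschitz in the supremum norm. Whenever $|\bw|$ is subharmonic and $\Delta|\bw|^2\ge2|D\bw|^2$, the mean value and Caccioppoli inequalities give, for $s\ge0$,
\begin{equation}\label{eq:cacc}
H(t+s)\le e^{2\ell s}H(t),\qquad \int_{t+1}^{t+2}\cE\le CH(t),
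\qquad \cE:=\|\bA'\|^2+\|\bA\|_{H^1(\Sp)}^2 .
\end{equation}

\subsection{Blow-ups and directions}

Until the end of Section~\ref{sec:generic}, solutions take values in a closed convex cone $K_0$ such that $\xi\cdot\eta\ge c_0|\xi||\eta|$ for $\xi,\eta\in K_0$, where $c_0>0$. The cone over the convex hull of a compact subset of $K$ has this property. If $\bg$ is $K_0$-valued, so is $\bu^{\bg}$, because each $\xi\cdot\bu$ is superharmonic where it is negative.

Fix a unit vector $\be_*\in K_0$ and put $u_*=\bu\cdot\be_*\ge c_0|\bu|$. At a zero $x$ of $\bu$ we have $Du_*(x)=0$, hence $D\bu(x)=0$, and (R1) gives $|\bu(y)|\le C|y-x|^2$.

\begin{lemma}\label{lem:class}
A blow-up is either a half-space solution or has energy $\alpha_n$. In the second case it belongs to $\cU$, or equals $p\be$ with $|\be|=1$ and $p\in\cP$ of rank at least two. Consequently, a zero $x$ is singular if and only if $W(\bu,x,r)\ge\alpha_n$ for all $r<\dist(x,\partial\Omega)$.
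\end{lemma}

\begin{proof}
Let $\bu$ be a blow-up and let $G$ be a component of $\{\bu\ne0\}\cap\Sp$. As in \cite{ASUW15}, we use that all components of $\bu$ solve the same linear equation. For $\xi\in\R^m$, the bounded function $z=\xi\cdot\bu/u_*$ solves $\operatorname{div}_{\Sp}(u_*^2\nabla z)=0$ in $G$. Testing with $z\chi_s^2$, where $\chi_s=\min\{1,(u_*/s-1)_+\}$, gives
\[
\int_Gu_*^2\chi_s^2|\nabla z|^2\le C\,\mathcal H^{n-1}(\Sp\cap\{s<u_*<2s\})\longrightarrow0\qquad(s\to0).
\]
Thus $\bn$ is constant on $G$. The restriction of $|\bu|$ to the cone over $G$, extended by zero, then solves the classical obstacle problem. Now apply (R3) and (R2).
\end{proof}

\begin{lemma}\label{lem:direction}
If $|\bu|\le M$ in $B_1$, then for every $\xi\in\R^m$,
\[
|\xi\cdot\bu|\le C(n,c_0,M)\,\|\xi\cdot\bu\|_{L^\infty(B_1)}\,|\bu|\qquad\text{in }B_{1/2}.
\]
In particular, if $p\be$ with $p\in\cP$ is a blow-up at $x$, then $\bn(y)\to\be$ as $y\to x$ in $\{\bu\ne0\}$.
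\end{lemma}

\begin{proof}
On $\{\bu\ne0\}$ the operator $\mathcal L=\Delta-1/|\bu|$ annihilates $\xi\cdot\bu$ and $u_*$. For $y\in B_{1/2}$,
\[
\mathcal Lu_*^2\ge c_0^2|\bu|,\qquad
\mathcal L|x-y|^4=4(n+2)|x-y|^2-\frac{|x-y|^4}{|\bu|}\le4(n+2)^2|\bu|.
\]
Hence $16|x-y|^4+C(Mu_*-u_*^2)$ is a nonnegative supersolution that is at least $1$ on $\partial B_{1/2}(y)$. Compare it with $\pm\xi\cdot\bu$ in $B_{1/2}(y)\cap\{\bu\ne0\}$ and evaluate at $y$. For the last assertion, apply the estimate to $\bu_{x,r_j}$ with $\xi\perp\be$, and use $\bn\cdot\be>0$.
\end{proof}

\subsection{Jacobi fields and Runge approximation}

Let $\Omega_{\bu}=\{\bu\ne0\}$. On this set define
\[
M=D\cN(\bu)=\frac{\mathrm{Id}-\bn\otimes\bn}{|\bu|},\qquad
\fa(\bw,\bz)=\int D\bw\cdot D\bz+\bw\cdot M\bz .
\]
For an open set $O$, let $\cX(O)$ consist of the $\bz\in H^1_0(O\cap\Omega_{\bu};\R^m)$ with $\fa(\bz,\bz)<\infty$, extended by zero. Maps with compact support in $O\cap\Omega_{\bu}$ are dense in this Hilbert space. Indeed, if $0\le\varphi_k\in C_c^\infty(O\cap\Omega_{\bu})$ tend to $|\bz|$ in $H^1$, then $\cN(\bz)\min\{|\bz|,\varphi_k\}$ tends weakly to $\bz$.

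A \emph{Jacobi field} in $O$ is a solution of $\Delta\bw=M\bw$ in $O\cap\Omega_{\bu}$ such that $\zeta\bw\in\cX(O)$ for all $\zeta\in C_c^\infty(O)$. If $B$ is a ball and $\mathbf f$ is Lipschitz on $\overline B$ and vanishes near $\{\bu=0\}$, the minimizer of $\fa$ in $\mathbf f+\cX(B)$ is a Jacobi field. We call it the \emph{Jacobi extension} of $\mathbf f$.

A \emph{variation} of a pair of solutions $(\bu,\tu)$ is a multiple of $\tu-\bu$ or, if $\tu=\bu$, a Jacobi field. For a variation, $|\bw|$ is subharmonic, and with $\overline M=\int_0^1D\cN((1-s)\bu+s\tu)\,ds$ we have
\begin{equation}\label{eq:variation}
\begin{gathered}
\Delta\bw=\overline M\bw\quad\text{and}\quad(\bn+\tn)\cdot\Delta\bw=0
\qquad\text{in }\Omega_{\bu}\cap\Omega_{\tu},\\
\tfrac12\Delta|\bw|^2\ge|D\bw|^2+\chi_{\Omega_{\bu}\cap\Omega_{\tu}}\,\bw\cdot\overline M\bw .
\end{gathered}
\end{equation}
For differences this follows from \eqref{eq:system} and \eqref{eq:kato}. For Jacobi fields, use $M\bn=0$ and test the equation with $\zeta\bw$ and $\zeta\bw/(|\bw|^2+s)^{1/2}$.

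Consider now the family in Theorem~\ref{thm:main}(ii). Since $I$ is compact, all $\bu^\tau$ take values in one cone $K_0$, and $|\bu^\tau|\ge c>0$ in a fixed collar of $\partial\Omega$. Let $I'$ be the set of $\tau\in(-1,1)^{\mathbb N}$ such that, for every $k$, the map $\R^k\ni\sigma\mapsto\bu^{\tau+\sigma}\in L^2(\Omega)$ is differentiable at $0$. By Rademacher's theorem for Hilbert-valued maps and Fubini's theorem, the Borel set $I'$ has full measure. The differential $J_\tau$ is defined on the space $\R^\infty$ of finitely supported sequences.

\begin{lemma}\label{lem:runge}
Let $\tau\in I'$ and $\bu=\bu^\tau$. Every $J_\tau\sigma$ is a Jacobi field in $\Omega$. If $\bu(x)=0$ and $B_\rho(x)\subset\Omega$, there is $r>0$ such that every Jacobi field in $B_\rho(x)$ lies in the closure of $J_\tau(\R^\infty)$ in $L^2(B_r(x))$.
\end{lemma}

\begin{proof}
\emph{Step 1. The differential.} Let $\bw_s=(\bu^{\tau+s\sigma}-\bu)/s$ and $\bw=J_\tau\sigma$. Let $\bh$ be a Lipschitz extension of $\sum\sigma_j\bh_j$ supported in the collar, where $\Delta\bw_s$ is bounded. Multiplying $\Delta\bw_s$ by $\bw_s-\bh$ gives $\int|D\bw_s|^2+\bw_s\cdot\Delta\bw_s\le C$. Hence $\Delta\bw=M\bw$ in $\Omega_{\bu}$, and $\fa(\bw,\bw)<\infty$ by Fatou's lemma.

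For $\pm s>0$ we have $\pm\bw_s\in K_0$ on $\{\bu=0\}$. Thus $\zeta\dist(\pm\bw_s,K_0)\in H_0^1(\Omega_{\bu})$ for $\zeta\in C_c^\infty(\Omega)$, and the same holds for the weak limits $\zeta\dist(\pm\bw,K_0)$. Since $|\xi|\le C\dist(\xi,K_0)+C\dist(-\xi,K_0)$, we obtain $\bw-\bh\in\cX(\Omega)$.

\emph{Step 2. Approximation.} Let $r$ be small and let $\mathbf f\in L^2(B_r(x))$ be orthogonal to $J_\tau(\R^\infty)$. Let $\bz\in\cX(\Omega)$ solve $\fa(\bz,\cdot)=\int\mathbf f\cdot(\cdot)$. With $\bw,\bh$ as above, $\fa(\bz,\bw)=0$ and $\fa(\bz,\bw-\bh)=\int\mathbf f\cdot\bw=0$, so $\fa(\bz,\bh)=0$. By density, $\bz$ has zero Cauchy data on $\partial\Omega$. Unique continuation for the inequality $|\Delta\bz|\le C|\bz|$ \cite{Aro57} shows that $\bz$ vanishes on every component of $\Omega_{\bu}\setminus\overline{B_r(x)}$ that reaches $\partial\Omega$.

Let $y$ lie in any other component. There $u_*-c_0|\cdot-y|^2/(2n)$ is subharmonic and is positive at $y$. It is therefore positive at some boundary point, which must lie on $\partial B_r(x)$, where $u_*\le Cr^2$. Hence $|y-x|\le Cr$. For small $r$ it follows that $\bz$ is supported in $B_{\rho/2}(x)$. Thus $\int\mathbf f\cdot\bv=\fa(\bz,\bv)=0$ for every Jacobi field $\bv$ in $B_\rho(x)$.
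\end{proof}

\section{A monotonicity formula for variations}\label{sec:mono}

Near a flat point, the equation for a variation is known only outside a thin cusp around a hyperplane. Inside the cusp we have only the energy inequality. This section shows that this information is enough to propagate lower bounds to all smaller scales.

\subsection{An inequality on the hemisphere}

In the next lemma all integrals are taken over $\Sp_+$. For $\ell=1$, let $\Phi$ be spanned by $\omega_n$. For $\ell=2$, let $\Phi$ be spanned by
\[
\phi_*=6\omega_n-(n+3)\omega_n^3,\qquad \omega_n\omega_1,\ \ldots,\ \omega_n\omega_{n-1}.
\]
Normalizing these functions gives an orthonormal basis $(\phi_i)$ of $\Phi$.

\begin{lemma}\label{lem:hemisphere}
Let $a\in H^1(\Sp_+)$, $b_i=\langle a,\phi_i\rangle$, and $T_i=\cB(a,\phi_i)$. Then
\begin{equation}\label{eq:hemisphere}
\cB(a)\ge2b\cdot T+2\lambda^{-2}|T|^2 .
\end{equation}
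If $\ell=2$, then $\cY\perp\Phi$, and $\cB\ge0$ on $\Phi^\perp$ with equality only on $\cY$.
\end{lemma}

\begin{proof}
The moments $I_k=\int_{\Sp_+}\omega_n^k$ satisfy $(n+k)I_{k+2}=(k+1)I_k$. For $\ell=2$ we have $L\phi_*=12\omega_n-(n+3)^2\omega_n^3$, and therefore
\begin{equation}\label{eq:moments}
\langle\phi_*,n\omega_n^2-1\rangle=0,\qquad
\langle\phi_*,\omega_n^2\rangle=2I_3,\qquad
\cB(\phi_*)=-\frac{(n+1)^3+32}{n+4}I_4 .
\end{equation}
The remaining basis functions vanish on the equator and solve $L\phi_i=0$. Thus $\cB(\phi_i)\le0$ in all cases.

The Neumann eigenfunctions on $\Sp_+$ are the spherical harmonics that are even in $\omega_n$. They split into mutually orthogonal sectors: the functions $a(\omega_n)$, with degrees $0,2,4,\ldots$; the functions $\omega_ia(\omega_n)$ for each $i<n$, with degrees $1,3,5,\ldots$; and a remainder with degrees at least two. Each $\phi_i$ lies in its own sector, so $\cB\le0$ on $\Phi$. On the sectors that contain no $\phi_i$ we have $\cB\ge0$.

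In the sector of $\phi=\phi_i$, the operator $L$ has one negative eigenvalue $-\mu_-$, its positive eigenvalues are at least $\mu_+$, and $\phi\perp\ker L$ by \eqref{eq:moments}. Here $(\mu_-,\mu_+)=(2n,2n+8)$ for $\phi_*$, and $(\mu_-,\mu_+)=(\lambda-1,\lambda+1)$ otherwise. In both cases $\mu_-^{-1}-\mu_+^{-1}>2\lambda^{-2}$. Every nonzero eigenvalue $\mu$ satisfies $(\mu+\mu_-)(\mu-\mu_+)/\mu\ge0$, whence
\[
-s:=\langle L^{-1}\phi,\phi\rangle\le\frac{\cB(\phi)}{\mu_-\mu_+}-\Bigl(\frac1{\mu_-}-\frac1{\mu_+}\Bigr)<-\frac2{\lambda^2}.
\]
For $a$ in this sector, $\hat a=a+s^{-1}\langle a,\phi\rangle L^{-1}\phi$ is $\cB$-orthogonal to $L^{-1}\phi$, on which $\cB$ is negative. Hence $\cB(a)+s^{-1}\langle a,\phi\rangle^2=\cB(\hat a)\ge0$, with equality only if $\hat a\in\ker L$. Summing over the sectors gives
\[
\cB(a)+\tfrac12\lambda^2|b|^2\ge0\qquad\text{for all }a\in H^1(\Sp_+),
\]
with equality only on $\ker L$. This proves the last assertion. Apply the inequality to $a-\sum\xi_i\phi_i$ and use $\cB\le0$ on $\Phi$. We get $\cB(a)\ge2\xi\cdot T-\frac12\lambda^2|b-\xi|^2$, and $\xi=b+2\lambda^{-2}T$ yields \eqref{eq:hemisphere}.
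\end{proof}

\subsection{The formula}

Fix $\bU\in\cU$, and rotate the domain so that $x\cdot\nu=x_n$. In what follows, $\be_\pm$ stands for $\be_+$ on $\{x_n>0\}$ and for $\be_-$ on $\{x_n<0\}$. Put
\[
M_0=D\cN(\bU)=\frac2{x_n^2}(\mathrm{Id}-\be_\pm\otimes\be_\pm),\qquad
G=\{r<|x|<\rho,\ |x_n|>|x|^{11/10}\}.
\]
We call $\bw\in H^1_{\rm loc}(B_\rho;\R^m)$ \emph{admissible on $(r,\rho)$} if $|\bw|$ is subharmonic in $B_\rho$,
\[
\bw\cdot\Delta\bw\ge0\quad\text{and}\quad|\Delta\bw-M_0\bw|\le|x|^{-19/10}|\bw|\qquad\text{in }G,
\]
and $\frac12\Delta|\bw|^2\ge|D\bw|^2+\chi_G\,\bw\cdot\Delta\bw$ in $B_\rho$.

\begin{remark}\label{rem:admissible}
Suppose that $|\bu-\bU|+|\tu-\bU|\le C_1|x|^{11/4}$ for $r<|x|<\rho$, and that $\rho$ is small in terms of $C_1$. In $G$ we have $|\overline M-M_0|\le C|x|^{11/4}|\bU|^{-2}\le C|x|^{-33/20}$. By \eqref{eq:variation}, every variation of $(\bu,\tu)$ is admissible on $(r,\rho)$.
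\end{remark}

On each hemisphere $\Sp_\pm$ consider the \emph{parallel} maps $\phi_i(\omega',|\omega_n|)\be_\pm$. If $\ell=2$, consider also the \emph{transversal} maps $\omega_n^2\xi$, where $\xi$ runs through an orthonormal basis of $\be_\pm^\perp$. Extend all these maps by zero to the other hemisphere and normalize them. We obtain an orthonormal family $(\varphi_i)$. Its span $\bPhi$ has dimension $2$ for $\ell=1$, and dimension
\[
q:=2n+2m-2\qquad\text{for }\ell=2.
\]
Let $\delta=\delta(t)=e^{-t/10}$, and let $\chi$ be a smooth cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. For large $t$, normalizing $\chi(|\omega_n|/\delta)\varphi_i$ gives an orthonormal family $(\varphi_i^t)$. Since the $\varphi_i$ are Lipschitz and vanish on the equator,
\begin{equation}\label{eq:cutoff}
\|\varphi_i^t-\varphi_i\|_{H^1(\Sp)}+\|\partial_t\varphi_i^t\|+\|\partial_t^2\varphi_i^t\|\le C\delta^{1/2}.
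\end{equation}
Fix $0\le\zeta\in C_c^\infty((1,2))$ with integral one. With $b_i(t)=\langle\bA(t),\varphi_i^t\rangle$, define
\begin{align*}
\cM&=\tfrac12H'-\tfrac\lambda2H+\lambda|b|^2-2b\cdot b'+\tfrac2\lambda|b'|^2,\\
\cQ^\ell_t(\bw)&=\int\zeta(s-t)\cM(s)\,ds-e^{-t/40}H(t).
\end{align*}
The quadratic form $\cQ_t^\ell$ is continuous along sequences that converge weakly in $H^1_{\rm loc}$ and in $C^1_{\rm loc}(G)$. It also depends continuously on $\bU$ and on the center.

\begin{proposition}\label{prop:mono}
Let $\bw$ be admissible on $(r,\rho)$, and let $t_0\ge T_0$, $t_1\ge2t_0$, and $r\le e^{-t_1-2}$, where $T_0$ is large in terms of $n$ and $m$.

\emph{(i)} If $e^{-t_0}<\rho$, then
\[
\cQ^\ell_{t_0}(\bw)+\frac12\int_{t_0+2}^{t_1}\|\bA'\|^2\le\cQ^\ell_{t_1}(\bw)\le CH(t_1).
\]

\emph{(ii)} Suppose that $e^{-t_0}=\rho$, that $\bA(t_0)$ lies in the span of the $\varphi_i^{t_0}$, and that $\int_{t_0}^{t_0+1}\cE\le C_1H(t_0)$. If $t_0$ is also large in terms of $C_1$, then $\cQ_{t_1}^\ell(\bw)\ge\frac12H(t_0)$.
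\end{proposition}

\begin{proof}
\emph{Step 1. The energy inequality.} Write $\bA=a_\pm\be_\pm+\bz$ on $\Sp_\pm$, with $\bz\perp\be_\pm$. Admissibility and \eqref{eq:cylinder} give, in distributions,
\[
\tfrac12(H''-\lambda H')\ge\|\bA'\|^2+\sum_\pm\cB(a_\pm)+\cB(\bz)
+\int_{\{|\omega_n|>\delta\}}\frac{2|\bz|^2}{\omega_n^2}-\delta H,
\]
where the forms are computed on each hemisphere separately. The positive function $y=\omega_n^2+\delta^{1/2}$ has zero normal derivative on the equator. Hence $\int|\nabla\bz|^2\ge-\int y^{-1}(\Delta_\Sp y)|\bz|^2$, and
\[
\cB(\bz)\ge-\int\frac{2+2n\delta^{1/2}}{\omega_n^2+\delta^{1/2}}\,|\bz|^2 .
\]
The weight is at most $2\omega_n^{-2}+C\delta^{1/2}$. It is also at most $C\delta^{-1/2}$, while $\int_{\{|\omega_n|<\delta\}}|\bz|^2\le C\delta\cE$. Therefore
\begin{equation}\label{eq:H-ineq}
\tfrac12(H''-\lambda H')\ge\|\bA'\|^2+\cB(a_+)+\cB(a_-)-C\delta^{1/2}\cE .
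\end{equation}

\emph{Step 2. The coefficients.} Testing \eqref{eq:cylinder} with $\varphi_i^t$ and using \eqref{eq:cutoff}, we get
\begin{equation}\label{eq:b-ode}
b''=\lambda b'+T+O(\delta^{1/2}\cE^{1/2}).
\end{equation}
For a parallel $\varphi_i$ we have $M_0\varphi_i=0$ and $T_i=\cB(\bA,\varphi_i)$. For a transversal $\varphi_i$ we may take $T_i=0$, because $L\omega_n^2=-2$ cancels the potential term. Differentiate $\cM$ and insert \eqref{eq:H-ineq}, \eqref{eq:b-ode}, and \eqref{eq:hemisphere}. The result is
\begin{equation}\label{eq:M-ineq}
\cM'\ge\|\bA'\|^2+2|b'+\lambda^{-1}T|^2-C\delta^{1/2}\cE\ge\|\bA'\|^2-Ce^{-t/20}\cE .
\end{equation}

\emph{Step 3. Summation of the errors.} Let $s_i\in(t_i+1,t_i+2)$ for $i=0,1$, and let $Y=\int_{s_0}^{s_1}\|\bA'\|^2$. For $t_0\le t\le s_1$ we have $H(t)\le CH(t_0)+2(t-t_0)Y$. By \eqref{eq:cacc},
\[
C\int_{s_0}^{s_1}e^{-t/20}\cE+e^{-t_1/40}H(t_1)\le C'e^{-t_0/20}H(t_0)+\tfrac12Y
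\]
when $T_0$ is large. Thus, for almost all $s_0$ and $s_1$,
\begin{equation}\label{eq:M-int}
\cM(s_1)-e^{-t_1/40}H(t_1)\ge\cM(s_0)-e^{-t_0/40}H(t_0)+\tfrac12Y .
\end{equation}
Averaging gives the first inequality in (i). The second follows from $|\cM|\le C\cE$ and \eqref{eq:cacc}.

In case (ii), \eqref{eq:b-ode} shows that $b$ is $C^1$ up to $t_0$, and \eqref{eq:M-ineq} shows that $H'(t_0+)$ exists in $[-\infty,\infty)$. Bessel's inequality $H\ge|b|^2$ is an equality at $t_0$, so $H'(t_0+)\ge2b\cdot b'$. Consequently,
\[
\cM(t_0+)\ge\tfrac\lambda2|b|^2-b\cdot b'+\tfrac2\lambda|b'|^2\ge\tfrac{3\lambda}8|b|^2\ge\tfrac34H(t_0).
\]
The hypothesis on $\cE$ allows us to take $s_0=t_0$ in \eqref{eq:M-int}, which proves (ii).
\end{proof}

\section{A dichotomy at singular points}\label{sec:dichotomy}

This section contains the main analysis that is specific to the system. For a solution defined near $\overline B_1$ and a unit vector $\be$, set
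\[
\cT(\bu,\be)=\inf_{p,\eta}\bigl(\|\bu-p\be\|_{L^\infty(B_1)}+\|\eta\bn-\be\|_{H^1(B_1)}\bigr).
\]
Here $p\in\cP$, and $\eta:\overline B_1\to[0,1]$ is Lipschitz and vanishes near $\{\bu=0\}$. A singular point $x$ is \emph{transparent} if, for some $\be$, we have $\cT(\bu_{x,e^{-i}},\be)\to0$ as the integer $i$ tends to infinity. It is \emph{flat} if there is $\bU\in\cU$ such that $\bu(x+y)=\bU(y)+O(|y|^{2+\gamma})$ for every $\gamma<1$.

\begin{theorem}\label{thm:dichotomy}
Every singular point of a $K_0$-valued solution is transparent or flat.
\end{theorem}

A subspace $Z$ of codimension at least two has zero capacity. Choosing $\eta$ as a cutoff around $Z$ gives the following criterion.

\smallskip\noindent(T) Suppose that $\bu_j\to p\be$ uniformly on $\overline B_1$, with $p\in\cP$. Suppose also that, for each compact $F\subset\overline B_1\setminus Z$, eventually $\bu_j\ne0$ on $F$ and $\int_F|D\bn_j|^2\to0$. Then $\cT(\bu_j,\be)\to0$.

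\smallskip
From now on, $0$ is a singular point of $\bu$, the profile of $\bu$ is $\bA$, and $E(t)=W(\bu,0,e^{-t})-\alpha_n\ge0$. Let $\bU\in\cU$ or $\bU=p\be$, let $r=e^{-t}$, and put $\varkappa=1-\cN(\bu_{0,r})\cdot\cN(\bU)$. Integration by parts and \eqref{eq:kato} give
\begin{gather}
E(t)=\int_{B_1}\bigl(|D(\bu_{0,r}-\bU)|^2+2\varkappa|\bu_{0,r}|\bigr)-2\|\bA(t)-\bU\|^2,\label{eq:E-id}\\
-\frac12\frac d{dt}\|\bA(t)-\bU\|^2=E(t)+\int_{B_1}\varkappa\,(|\bU|-|\bu_{0,r}|).\label{eq:monneau}
\end{gather}
The second identity is the analogue of Monneau's formula. Its last term has no sign when $m\ge2$.

\subsection{Blow-ups of higher rank}

\begin{lemma}\label{lem:rank}
If some blow-up at $0$ is $p\be$, with $p$ of rank at least two, then $0$ is transparent.
\end{lemma}

\begin{proof}
Let $\vartheta(r)$ be the diameter of $\bn(B_r\cap\Omega_{\bu})$. By Lemma~\ref{lem:direction}, $\vartheta(r)\to0$ and $|\bn-\be|\le\vartheta(r)$ in $B_r\cap\Omega_{\bu}$. We claim that there are $\rho,\delta\in(0,1)$ such that
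\begin{equation}\label{eq:osc}
\vartheta(\rho r)\le\tfrac12\vartheta(r)\qquad\text{whenever }r\le\delta\text{ and }\|\bu_{0,r}-p\be\|\le\delta .
\end{equation}
To see this, let $r_j\to0$, $\bu_j=\bu_{0,r_j}\to p\be$, and $\vartheta_j=\vartheta(r_j)>0$. The maps $\bz_j=(\bu_j-(\bu_j\cdot\be)\be)/\vartheta_j$ satisfy $|\bz_j|\le|\bu_j|$ and $|\Delta\bz_j|\le1$ in $B_1$. A subsequence converges locally uniformly to a solution of $\Delta\bz=\bz/p$ with $|\bz|\le p$.

Since $\{p>0\}\cap\Sp$ is connected, the positive eigenfunction $p$ spans the first eigenspace of $-\Delta_\Sp+1/p$. Separation of variables and subharmonicity of $|\bz-p\xi|$ give $|\bz-p\xi|\le C|x|^{2+\beta}$ in $B_{1/2}$ for some $\xi\perp\be$. The constants $C,\beta>0$ depend only on $p$. The components of $\bz_j-(\bu_j\cdot\be)\xi$ are linear functions of $\bu_j$. Lemma~\ref{lem:direction} at scale $2\rho$ thus yields $|\bz_j/(\bu_j\cdot\be)-\xi|\le C\rho^\beta$ in $B_\rho\cap\Omega_{\bu_j}$ for large $j$. Hence $\vartheta(\rho r_j)\le C\rho^\beta\vartheta_j$, which proves \eqref{eq:osc} for small $\rho$.

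By \eqref{eq:monneau}, $\frac d{dt}\|\bA-p\be\|^2\le C\vartheta(e^{-t})^2$. Start from times $t_j$ with $\bA(t_j)\to p\be$. As long as $\|\bA-p\be\|\le\delta$, \eqref{eq:osc} gives
\[
\|\bA(t)-p\be\|^2\le\|\bA(t_j)-p\be\|^2+C\vartheta(e^{-t_j})^2 .
\]
The right-hand side tends to zero, so for large $j$ this holds for all $t\ge t_j$. Thus $\bu_{0,r}\to p\be$ in $C^1_{\rm loc}$, and (T) applies with $Z=\{p=0\}$.
\end{proof}

\subsection{Linearization at two-plane solutions}

The set $\cU$ is a compact $C^1$ submanifold of $L^2(\Sp)$, and $\theta(\bU)=|\be_+-\be_-|$ is Lipschitz on it. When $x\cdot\nu=x_n$, the tangent space $T\cU$ consists of the maps
\[
x_n(b\cdot x')\be_\pm+x_n^2\xi_\pm,\qquad b\in\R^{n-1},\quad\xi_\pm\perp\be_\pm .
\]
Note that $T\cU\subset\bPhi$.

Let $\bu_j$ be $K_0$-valued solutions near $\overline B_1$. Let $\bU_j\in\cU$ satisfy $0<\eps_j:=\|\bu_j-\bU_j\|\to0$, and rotate so that each $\bU_j$ vanishes on $\Pi$. Put $\theta_j=\theta(\bU_j)$ and $\bv_j=(\bu_j-\bU_j)/\eps_j$. By \eqref{eq:kato}, the $\bv_j$ are locally bounded in $B_1$, and the measures $\frac12\Delta|\bv_j|^2=|D\bv_j|^2+\bv_j\cdot\Delta\bv_j$ have locally bounded mass. Passing to a subsequence, we may assume that
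\begin{equation}\label{eq:limit}
\be_\pm^j\to\be_\pm\in K_0,\qquad\theta_j^4/\eps_j\to\kappa\in[0,\infty],\qquad
\bv_j\rightharpoonup\bv=h\be_\pm+\bz\ \text{ in }H^1_{\rm loc}(B_1),
\end{equation}
where $\bz\perp\be_\pm$. We write $\bA_{\bv}$ for the profile of $\bv$, and $h^{\rm e}$ for the part of $h$ that is even in $x_n$.

\begin{lemma}\label{lem:limit}
\emph{(i)} The map $\bv$ solves $\Delta\bv=M_0\bv$ off $\Pi$ and is admissible on $(0,1)$. The map $\bv-h^{\rm e}\be_\pm$ is an orthogonal sum of homogeneous solutions of integer degrees. Its term of degree two is the projection of $\bA_{\bv}(s)$ onto $T\cU$, for every $s>0$.

\emph{(ii)} If $\kappa=\infty$, then $\bv=0$ on $\Pi$. If $\kappa>0$, then $\bv=0$ on every closed disc in $\Pi\cap B_1$ that is a null set for $\Delta|\bv|^2$.

\emph{(iii)} If $\kappa=0$, then $\be_+=\be_-=:\be$ and $h^{\rm e}$ solves the Signorini problem. If, in addition, $h^{\rm e}$ is nonzero and $2$-homogeneous, then $h^{\rm e}\in\cY$ and $\cT((\bu_j)_{0,1/e},\be)\to0$.
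\end{lemma}

\begin{proof}
\emph{Step 1. Proof of \emph{(i)}.} The equation passes to the limit off $\Pi$. Admissibility and the property $\bz/x_n\in L^2_{\rm loc}$ follow from Fatou's lemma. In particular, $\bz$ has zero trace on $\Pi$, so the two traces of $h$ agree and the odd part of $h$ is harmonic in $B_1$. On each side $\Delta\bz=2\bz/x_n^2$. Regard $\bz/x_n^2$ as a map on a ball of $\R^{n-1}\times\R^5$ that is radial in the last five variables. It is in $H^1_{\rm loc}$ and harmonic off a subspace of codimension five, hence harmonic. Expansion in spherical harmonics gives (i).

\emph{Step 2. Proof of \emph{(ii)}.} We omit the index $j$ and work in a compact subset of $B_1$. Let $\bw=\bu-\bU$, and let $\bw_\pm$ be its component orthogonal to $\be_\pm$. Then $|\bw_+|+|\bw_-|\ge c\theta|\bw|$. For $0<\pm x_n<\sqrt\eps$ we have $|\bu|\le C\eps$, so \eqref{eq:kato} gives
\[
|\bw_\pm|^2\le2|\bu|^2(1-\bn\cdot\be_\pm)\le C\eps\,\bw\cdot\Delta\bw .
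\]
Use the inequality $|f(0)|^2\le C\int_0^{\sqrt\eps}(\eps^{-1/2}|f|^2+\eps^{1/2}|f'|^2)$ on vertical segments. For a closed disc $F\subset\Pi\cap B_1$ we obtain
\[
\frac{\theta_j^2}{\sqrt{\eps_j}}\int_F|\bv_j|^2\le C\int_{F\times(-\sqrt{\eps_j},\sqrt{\eps_j})}\Delta|\bv_j|^2 .
\]
The traces converge in $L^2(F)$, and the upper limit of the last integral is at most $(\Delta|\bv|^2)(F)$. This proves (ii).

\emph{Step 3. The Signorini problem.} Let $\kappa=0$, and again omit $j$. Put $\xi=\be_+-\be_-$ and $\varsigma=\theta^2+\theta\eps$. Since $\xi\cdot\be_\pm=\pm\theta^2/2$, we have $|\xi\cdot\bu|\le C\varsigma$ locally. Lemma~\ref{lem:direction} improves this to $|\xi\cdot\bu|\le C\varsigma|\bu|$. In $\{|x_n|<2\sqrt\eps\}$ it follows that $|\xi\cdot\bu|\le C\varsigma\eps$ and $|\Delta(\xi\cdot\bu)|\le C\varsigma$. Hence $|D(\xi\cdot\bu)|\le C\varsigma\sqrt\eps$ in $\{|x_n|<\sqrt\eps\}$.

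Let $\psi:\R\to[-1,1]$ be smooth and equal to the sign function outside $(-1,1)$. Define
\[
\mathbf E=\tfrac12(\be_++\be_-)+\tfrac12\psi(x_n/\sqrt\eps)\,\xi,\qquad
h_j=\eps^{-1}\bigl(\bu\cdot\mathbf E-\tfrac12x_n^2\bigr).
\]
Then $|\mathbf E|\le1$, $h_j\to h$ in $L^1_{\rm loc}$, and $\Delta h_j\le C\varsigma\eps^{-1}\chi_{\{|x_n|<\sqrt\eps\}}$. Since $\varsigma/\sqrt\eps\to0$, the function $h_j$ is locally the sum of a superharmonic function and a function of $x_n$ that tends uniformly to zero. Thus $\Delta h\le0$. On $\Pi$ we have $\bv_j\in K_0$, so $h\ge0$ there. The restriction to $\Pi$ of the inequality $\Delta|\bv|^2\ge0$ reads $h\Delta h\ge0$. Hence $h\Delta h=0$, and $h^{\rm e}$ solves the Signorini problem.

\emph{Step 4. Transparency.} Let $h^{\rm e}\ne0$ be $2$-homogeneous. Pairing it on $\Sp$ with $|x'|^2-(n-1)x_n^2$ shows that the nonpositive measure $\Delta h^{\rm e}$ vanishes, so $h^{\rm e}\in\cY$. The set $Z=\Pi\cap\{h^{\rm e}=0\}$ is then a subspace of codimension at least two. The mean value inequality gives $h_j\ge h-o(1)$ locally uniformly. Since $|\bu_j|\ge\frac12x_n^2+\eps_jh_j$, we get $|\bu_j|\ge c\eps_j$ on each compact subset of $B_1\setminus Z$, for large $j$. There
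\[
c|D\bn_j|^2\le\eps_j^{-1}|\bu_j||D\bn_j|^2=\Delta\bigl[\eps_j^{-1}(|\bu_j|-\tfrac12x_n^2)\bigr].
\]
The function in brackets is bounded by $|\bv_j|$ and converges to the harmonic function $h$. Thus $D\bn_j\to0$ in $L^2_{\rm loc}(B_1\setminus Z)$, and (T) applies.
\end{proof}

\subsection{The two regimes}

By Lemmas~\ref{lem:class} and~\ref{lem:rank}, we may assume from now on that
\[
\eps(t):=\dist_{L^2(\Sp)}(\bA(t),\cU)\longrightarrow0 .
\]
We may also assume that $\eps(t)>0$, since otherwise $\bu$ equals a two-plane solution near $0$. Let $\bU(t)$ be a nearest point and let $\theta(t)=\theta(\bU(t))$. To each sequence $t_j\to\infty$ we apply \eqref{eq:limit} with $\bu_j=\bu_{0,e^{-t_j}}$ and $\bU_j=\bU(t_j)$. By \eqref{eq:E-id}, the Caccioppoli inequality, and (R2),
\begin{equation}\label{eq:dissipation}
E(t+1)\le C\eps(t)^2,\qquad\text{and hence}\qquad\int_1^\infty\|\bA_{\bv}'\|^2\le C .
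\end{equation}

\begin{lemma}\label{lem:decay}
For every $R>0$ there is $\varrho<1$ such that $E(t+1)\le\varrho E(t)$ for all sufficiently large $t$ with $\eps(t)\le R\theta(t)^4$.
\end{lemma}

\begin{proof}
Otherwise there are $t_j\to\infty$ with $\kappa>0$ and
\begin{equation}\label{eq:contra}
E(t_j+1)>jD_j^2,\qquad D_j^2:=\int_{t_j}^{t_j+1}\|\bA'\|^2=\tfrac12\bigl(E(t_j)-E(t_j+1)\bigr).
\end{equation}

\emph{Step 1. Competitors of low energy.} Let $\cF(\bG)=\cB(\bG)+2\int_\Sp|\bG|$. Comparison of $\bu$ with the homogeneous extension of its trace gives $\cF(\bA(t))\ge(n+2)(\alpha_n+E(t))$.

Put $a_\nu=\frac12(\omega\cdot\nu)_+^2$. Since $La_\nu=-\chi_{\{a_\nu>0\}}$, we have $\cB(a_\nu)=-\int a_\nu$, and $\cB(a_\nu,a_\mu)\le0$ for all unit vectors $\nu,\mu$. Consequently, if $\bG=a_{\nu_+}\xi_++a_{\nu_-}\xi_-$ and $\xi_+\cdot\xi_-\ge0$, then
\begin{equation}\label{eq:competitor}
\cF(\bG)\le\sum_\pm(2|\xi_\pm|-|\xi_\pm|^2)\int_\Sp a_{\nu_\pm}\le(n+2)\alpha_n .
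\end{equation}
Here $\xi_\pm\in\R^m$ and $\nu_\pm\in\Sp$ are independent parameters. By acuteness, \eqref{eq:competitor} holds for all members of this family near $\bU=\lim\bU_j$. The tangent vectors to the family at $\bU$ are
\begin{equation}\label{eq:tangent}
\tfrac12\omega_n^2\,\dot\xi_\pm+|\omega_n|(a_\pm\cdot\omega')\be_\pm,\qquad\dot\xi_\pm\in\R^m,\quad a_\pm\in\R^{n-1}.
\end{equation}
By \eqref{eq:moments}, they project isomorphically onto $\bPhi$. The inverse function theorem gives members $\bG_j$ with $\bG_j-\bA(t_j)\perp\bPhi$, whose parameters differ from those of $\bU_j$ by $O(\eps_j)$.

\emph{Step 2. The remainder.} Let $\psi_j(t)=\bG_j-\bA(t)$ and $d_j=\sup_{[t_j,t_j+1]}\|\psi_j\|$. By \eqref{eq:cylinder},
\[
\cF(\bA)-\cF(\bG_j)+\cB(\psi_j)+2\int_\Sp\bigl(|\bG_j|-\bG_j\cdot\cN(\bA)\bigr)
=-2\langle\bA''-\lambda\bA',\psi_j\rangle .
\]
Integrate against the weight $\zeta_j=6(t-t_j)(t_j+1-t)$ on $(t_j,t_j+1)$, and integrate by parts in $t$. Together with Step~1, this gives
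\begin{equation}\label{eq:remainder}
E(t_j+1)+\int\zeta_j\Bigl[\cB(\psi_j)+2\int_\Sp\bigl(|\bG_j|-\bG_j\cdot\cN(\bA)\bigr)\Bigr]\le CD_jd_j .
\end{equation}
Since $\cB(\psi_j)\ge-2nd_j^2$, \eqref{eq:contra} forces $d_j>0$ and $D_j=o(d_j)$. In particular $d_j\le C\eps_j$. Moreover, \eqref{eq:remainder} bounds $\psi_j/d_j$ in $H^1$ on compact subcylinders. A subsequence therefore converges in $L^2(\Sp)$, uniformly in time, to a time-independent $\psi\in H^1(\Sp)$ with $\|\psi\|=1$ and $\psi\perp\bPhi$.

Write $\psi=Y_\pm\be_\pm+\psi^\perp$ with $\psi^\perp\perp\be_\pm$. Away from the equator we have $2(|\bG_j|-\bG_j\cdot\cN(\bA))=|\bG_j||\cN(\bG_j)-\cN(\bA)|^2$. Lower semicontinuity in \eqref{eq:remainder} yields
\[
\cB(Y_+)+\cB(Y_-)+\cB(\psi^\perp)+\int_\Sp\frac{2|\psi^\perp|^2}{\omega_n^2}\le0 .
\]
The last two terms add up to $\sum_\pm\int_{\Sp_\pm}\omega_n^4|\nabla(\psi^\perp/\omega_n^2)|^2$. Lemma~\ref{lem:hemisphere} and $\psi\perp\bPhi$ now give $\psi^\perp=0$ and $Y_\pm\in\cY$. We extend $\psi$ and $\bG_j$ to $2$-homogeneous maps. The trace of $\psi$ on $\Pi$ is a nonzero polynomial.

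\emph{Step 3. Identification of $\bv$.} The maps $(\bA(t_j)-\bU_j)/\eps_j$ converge strongly to the sum of a vector \eqref{eq:tangent} and $-c\psi$, where $c=\lim d_j/\eps_j$. This limit has norm one and is orthogonal to $T\cU$. It equals $\bA_{\bv}(s)$ for $0<s<1$, because $D_j=o(\eps_j)$. Since $h$ is harmonic off $\Pi$, we have $\dot\xi_\pm\cdot\be_\pm=0$. Orthogonality to $T\cU$ then gives $\dot\xi_\pm=0$ and $a_+=a_-=:a$. Thus
\[
\bv=\bigl(|x_n|\,a\cdot x'-cY_\pm\bigr)\be_\pm\qquad\text{for }e^{-1}<|x|<1 .
\]
On $\Pi$, the measure $\Delta|\bv|^2$ has density $-2c(Y_++Y_-)\,a\cdot x'$. This density is odd and nonnegative, so it vanishes. Lemma~\ref{lem:limit}(ii) gives $c=0$. Hence $a\ne0$ and $d_j=o(\eps_j)$.

\emph{Step 4. The gap between the phases.} Take a small ball $B$ compactly contained in $\{e^{-1}<|x|<1,\ a\cdot x'<0\}$ and centered on $\Pi$. In $B$, the supports of the two terms of $\bG_j$ are separated by a slab $\Sigma_j=\{|x_n|<c_1\eps_j\}$ with $c_1>0$. Normalizing the vectors $\xi_\pm$ changes $\bG_j$ by $o(\eps_j)$ and produces an exact solution $\widetilde\bG_j$ in $B$. By \eqref{eq:kato},
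\[
\Delta|\bu_j-\widetilde\bG_j|\ge\chi_{\Sigma_j\cap\{\bu_j\ne0\}}\quad\text{in }B,
\qquad\text{while}\qquad\|\bu_j-\widetilde\bG_j\|_{L^1(B)}=o(\eps_j).
\]
Hence $|\Sigma_j\cap\{\bu_j\ne0\}\cap\frac12B|=o(\eps_j)$. It follows that, for all points of $\Pi\cap\frac14B$ outside a set of measure $o(1)$, the map $(\bG_j-\bu_j)/d_j$ has a zero on the vertical segment of length $2c_1\eps_j$ through the point. These maps are bounded in $H^1(B)$, so their traces on $\Pi\cap\frac14B$ tend to zero in measure. This contradicts Step~2.
\end{proof}

The rate in Lemma~\ref{lem:decay} depends on $R$, so the lemma alone does not prevent the solution from leaving the regime $\eps\le R\theta^4$. For this we use the monotonicity formula.

\begin{lemma}\label{lem:no-return}
If $\limsup_{t\to\infty}\theta(t)^4/\eps(t)>0$, then $\bA(t)$ converges exponentially to a two-plane solution with $\be_+\ne\be_-$.
\end{lemma}

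\begin{proof}
Choose $t_j\to\infty$ with $\eps_j\le R\theta_j^4$, and let $\bv$ be a corresponding limit.

\emph{Step 1. The profile $\bA_{\bv}$ is bounded.} If $\kappa=\infty$, then $\bv$ vanishes on $\Pi$ and is an orthogonal sum of homogeneous solutions. By \eqref{eq:dissipation}, none of them has degree less than two, so the claim holds.

Let $\kappa<\infty$, and suppose that $\|\bA_{\bv}(s_k)\|\to\infty$. By \eqref{eq:cacc} and \eqref{eq:dissipation}, a subsequence of $\bA_{\bv}(s_k+\cdot)/\|\bA_{\bv}(s_k)\|$ converges to a time-independent profile $\bA_*$ of norm one. Lemma~\ref{lem:limit}(i) gives $\bA_*\perp T\cU$. If $j_k$ grows fast enough, $\bA_*$ is also the profile of the limit \eqref{eq:limit} for the rescalings of $\bu$ at times $t_{j_k}+s_k$ and the same $\bU_{j_k}$. Here the angles are unchanged and the distances are multiplied by $(1+o(1))\|\bA_{\bv}(s_k)\|$, so the new value of $\kappa$ is zero. By Lemma~\ref{lem:limit}(iii), $\bA_*=Y\be$ with $Y\in\cY$, and thus $\bA_*\perp\bPhi$. The definition of $\cM$ and \eqref{eq:dissipation} now give
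\[
\cQ^2_{s_k}(\bv)/\|\bA_{\bv}(s_k)\|^2\longrightarrow-\lambda/2 .
\]
However, Proposition~\ref{prop:mono}(i) bounds $\cQ^2_{s_k}(\bv)$ from below. This is a contradiction.

\emph{Step 2. Iteration.} Let $S=2+\sup_s\|\bA_{\bv}(s)\|$. Suppose that $j$ is large, $t\ge t_j$, and $\|\bA(t)-\bU_j\|\le S\eps_j$. Then $|\theta(t)-\theta_j|\le CS\eps_j\le\theta_j/2$, so $\eps(t)\le16RS\,\theta(t)^4$. Let $\varrho$ be the constant of Lemma~\ref{lem:decay} for $16RS$. If the bound $S\eps_j$ holds at the times $t_j+1,\ldots,t_j+k$, then \eqref{eq:dissipation} gives
\[
\|\bA(t_j+k+s)-\bA(t_j+k)\|\le E(t_j+k)^{1/2}\le C\varrho^{k/2}\eps_j,\qquad0\le s\le1 .
\]
Choose $k_0$ with $C\sum_{k\ge k_0}\varrho^{k/2}\le1$. Then fix $j$ so large that $\|\bA(t_j+k)-\bU_j\|\le(S-1)\eps_j$ for $1\le k\le k_0$. By induction, the bound $S\eps_j$ holds for all $k$. Hence $\bA(t)$ converges exponentially, and the limit has $\theta\ge\theta_j/2>0$.
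\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
By Lemma~\ref{lem:no-return}, there are two cases. Either $\eps(t)$ decays exponentially and $\kappa=\infty$ along every sequence, or $\kappa=0$ along every sequence. For any sequence $t_j$ and its limit $\bv$,
\[
\eps(t_j+s)/\eps(t_j)\longrightarrow f(s):=\dist(\bA_{\bv}(s),T\cU)\quad(s>0),\qquad f(0+)\le1 .
\]
By Lemma~\ref{lem:limit}, $f^2$ is the sum of the function $H$ associated with $h^{\rm e}$ and of terms $c_ke^{-2(k-2)s}$, where $c_k\ge0$ and $k\ne2$ is an integer. If $\kappa=\infty$, then $h^{\rm e}$ is itself a sum of homogeneous harmonic functions on each half-ball. If $\kappa=0$, then (R4) applies. In both cases $f$ is zero or log-convex. If $f=ce^{-\beta s}$ on an interval, with $c>0$, then each summand is a multiple of $e^{-2\beta s}$ there. This is impossible for $0<\beta<1$. Finally, $f$ grows at most like $\sqrt s$ by \eqref{eq:dissipation}, so it is nonincreasing.

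Put $\mu_i=\log(\eps(i)/\eps(i+1))$ and fix $\beta\in(0,1)$. For large $i$, the inequality $\mu_i\le\beta$ implies $\mu_{i+1}<\beta$. Otherwise some limit would satisfy $f(1)\ge e^{-\beta}$ and $f(2)\le e^{-\beta}f(1)$, and log-convexity would give $f=e^{-\beta s}$ on $(0,2)$. For the same reason, $\mu_i$ cannot converge to $\beta$. Therefore
\[
\text{either}\quad\liminf\mu_i\ge1\qquad\text{or}\qquad\limsup\mu_i\le0 .
\]

In the first case, $\eps(i)=O(e^{-\gamma i})$ for all $\gamma<1$. By \eqref{eq:cacc}, $\|\bU(i+1)-\bU(i)\|\le C\eps(i)$, so $\bU(i)$ converges at the same rate to some $\bU$. Since $|\bu-\bU|$ is subharmonic, $0$ is flat.

In the second case, $\eps$ does not decay exponentially, so $\theta^4/\eps\to0$. By Lemma~\ref{lem:direction}, all blow-ups have the same direction $\be$. Along every sequence of integers we have $f(k)\ge1$ for $k\in\mathbb N$, hence $f\equiv1$. Thus $h^{\rm e}$ is nonzero and $2$-homogeneous, and $0$ is transparent by Lemma~\ref{lem:limit}(iii).
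\end{proof}

\section{Proof of generic regularity}\label{sec:generic}

We now select a space of perturbations at each singular point and carry out the covering argument. Fix
\[
\gamma=1-\frac1{2n},\qquad\Theta=e^{2\gamma},\qquad\cQ^0_t(\bw)=H(t+1)-\Theta H(t),
\]
where $H$ is computed with $\ell=2$. The form $\cQ^0$ plays at transparent points the role that $\cQ^1$ and $\cQ^2$ play at flat points.

\begin{lemma}\label{lem:three}
There is $\delta_0=\delta_0(n,m,K_0)>0$ with the following property. Let $\cT(\bu,\be)\le\delta_0$ and $\cT(\tu,\be)\le\delta_0$, and let $\bw$ be a variation of $(\bu,\tu)$ near $\overline B_1$. Then $\cQ^0_0(\bw)>0$ implies $\cQ^0_1(\bw)>0$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_0\to0$, normalized by $H(0)=1$. After passing to a subsequence, $\bu_j\to p\be$, $\tu_j\to\tilde p\be$, and $\bw_j\rightharpoonup\bw=h\be+\bz$ with $\bz\perp\be$. For suitable cutoffs, $\eta_j\tilde\eta_j(\bn_j+\tn_j)\to2\be$ in $H^1(B_1)$. By \eqref{eq:variation}, for $\varphi\in C_c^\infty(B_1)$,
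\[
\int D\bw_j\cdot D\bigl(\varphi\,\eta_j\tilde\eta_j(\bn_j+\tn_j)\bigr)=0 .
\]
Hence $h$ is harmonic in $B_1$. Let $\bar p=(p+\tilde p)/2$. Fatou's lemma and Jensen's inequality in \eqref{eq:variation} give $\frac12\Delta|\bz|^2\ge|D\bz|^2+|\bz|^2/\bar p$. For almost every $r$ and every $s>0$, it follows that
\[
\int_{\partial B_r}\bz\cdot\partial_r\bz\ge\int_{B_r}\Bigl(|D\bz|^2+\frac{\Delta\bar p}{\bar p+s}|\bz|^2\Bigr)
\ge\int_{\partial B_r}\frac{\partial_r\bar p}{\bar p+s}|\bz|^2 .
\]
Letting $s\to0$ shows that the norm of the profile of $\bz$ is nonincreasing.

Thus $H=H_1+H_2$ for the limit $\bw$, where $H_1=c_1e^{4t}+c_2e^{2t}$ comes from the affine part of $h$, and $H_2\ge0$ is nonincreasing. Put $X=H_1(1)-\Theta H_1(0)$. Since $H(0+)\le1$ and $H(1)\ge\Theta$, we have $X>0$ and $X\ge(\Theta-1)H_2(1)$. Therefore
\[
\cQ_1^0(\bw)\ge e^2X-\Theta H_2(1)\ge\Bigl(e^2-\frac\Theta{\Theta-1}\Bigr)X>0,
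\]
which contradicts $\cQ_1^0(\bw_j)\le0$.
\end{proof}

\begin{proposition}\label{prop:spaces}
Let $\tau\in I'$, let $x$ be a singular point of $\bu^\tau$, and center all forms at $x$.

\emph{(i)} If $x$ is transparent, there is a subspace $V_0\subset\R^\infty$ of dimension $n+1$ on which $\cQ_t^0\circ J_\tau$ is positive definite for all large integers $t$.

\emph{(ii)} If $x$ is flat, there are subspaces $V_1\subset V_2\subset\R^\infty$, of dimensions $1$ and $q$, such that $\cQ_t^\ell\circ J_\tau$ is positive definite on $V_\ell$ for $\ell=1,2$ and all large $t$.
\end{proposition}

\begin{proof}
\emph{Step 1. Local Jacobi fields.} In case (i), let $\eta_i\bn_i\to\be$ in $H^1(B_1)$ for the rescalings $\bu^\tau_{x,e^{-i}}$. For an affine function $P$, let $\bw_{i,P}$ be the Jacobi extension of $P\eta_i\bn_i$ in $B_1$. Since $M\bn=0$, its energy is at most $\int_{B_1}|DP|^2+o(1)$. Dirichlet's principle gives $\bw_{i,P}\to P\be$ in $H^1(B_1)$. For a large fixed $i$, it follows that $\cQ^0_1(\bw_{i,P})>0$ for all $P\ne0$. By Lemma~\ref{lem:three}, positivity persists at all later integer times.

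In case (ii), take $t_0$ large and consider the Jacobi extensions to $B_{e^{-t_0}}(x)$ of boundary profiles in the span of the $\varphi_i^{t_0}$. They are admissible by Remark~\ref{rem:admissible}. Cutting off the boundary profile on $t_0<t<t_0+1$ gives a competitor, which shows that $\int_{t_0}^{t_0+1}\cE\le C(n,m)H(t_0)$. By Proposition~\ref{prop:mono}(ii), $\cQ_t^\ell$ is positive definite on this space for all large $t$.

\emph{Step 2. Approximation.} Apply Lemma~\ref{lem:runge} to a basis of each of these spaces, and fix a large integer $t$ with $e^{-t}<r$. For Jacobi fields, $L^2$ convergence implies convergence in $H^1_{\rm loc}$ and in $C^1_{\rm loc}(\Omega_{\bu})$. We obtain subspaces of $\R^\infty$, of dimensions $n+1$, $2$, and $q$, on which $\cQ_t^\ell\circ J_\tau$ is positive definite for $\ell=0,1,2$, respectively. Lemma~\ref{lem:three} and Proposition~\ref{prop:mono}(i) extend this to all large times. This proves (i).

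\emph{Step 3. The inclusion.} Let $V_1=\R\sigma$ be a line in the two-dimensional space. By Proposition~\ref{prop:mono}(i) with $\ell=1$, the profile of $J_\tau\sigma$ with $\ell=2$ satisfies $\|\bA(t)\|\ge ce^t$. Thus $\int^\infty\|\bA'\|^2=\infty$, and the same proposition with $\ell=2$ gives $\cQ_t^2(J_\tau\sigma)\to\infty$. For a large $t$, consider $\cQ^2_t\circ J_\tau$ on the sum of $V_1$ and the $q$-dimensional space. It is positive on $V_1$ and has positive index at least $q$. Hence $V_1$ lies in a $q$-dimensional subspace $V_2$ on which it is positive definite, and this again persists for all large times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. Uniform classes.} Translation and restriction of the competitors in the definition of $\cT$ give
\begin{equation}\label{eq:shift}
\cT(\bu_{x,e^{-i}},\be)\le C_2\bigl(\cT(\bu_{\tilde x,e^{1-i}},\tilde\be)+e^i|x-\tilde x|+|\be-\tilde\be|\bigr)
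\end{equation}
if $|x-\tilde x|\le e^{-i}$, where $C_2=C_2(n)\ge1$. Put $\delta_1=\min\{1,\delta_0\}/(3C_2)$.

For large $k$, let $\mathbf T_k$ be the set of triples $\fp=(\tau,x,\be)$ such that $\tau\in I'$, $x$ is singular for $\bu^\tau$, and $\cT(\bu^\tau_{x,e^{-i}},\be)$ tends to zero and is at most $\delta_1$ for $i\ge k$. Let $\mathbf F_k$ be the set of $\fp=(\tau,x,\bU)\in I'\times\Omega\times\cU$ such that
\[
|\bu^\tau(x+y)-\bU(y)|\le k|y|^{2+\gamma}\qquad\text{for }|y|\le1/k .
\]
These sets are Borel, since $\cT$ is upper semicontinuous. The proof of Proposition~\ref{prop:spaces}(ii) uses only this expansion, so it applies to every point of $\mathbf F_k$. By Theorem~\ref{thm:dichotomy}, assertion (ii) follows once we show that each such set $\mathbf S$ has null projection to $I$.

\emph{Step 2. Localization.} Fix $\bar\fp\in\mathbf S$ with first entry $\bar\tau$. Proposition~\ref{prop:spaces} provides spaces $V_\ell$ and an integer $t$, which we take large in terms of $k$. Let $V$ denote $V_0$ or $V_2$, according to the class. We claim that there is $\eta\in(0,\delta_1/2)$ such that $\bw=\bu^{\tau+\sigma}-\bu^\tau$ satisfies
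\begin{equation}\label{eq:start}
\cQ_t^\ell(\bw)\ge\eta|\sigma|^2
\end{equation}
whenever $\fp\in\mathbf S$ is within distance $\eta$ of $\bar\fp$, $\sigma\in V_\ell$, $|\sigma|\le\eta$, and $\|\bw-J_{\bar\tau}\sigma\|_{L^2(\Omega)}\le2\eta|\sigma|$. The form in \eqref{eq:start} is the one associated with $\fp$. Indeed, as $\eta\to0$, the maps $\bw/|\sigma|$ subconverge to $J_{\bar\tau}\bar\sigma$ for a unit vector $\bar\sigma\in V_\ell$. By \eqref{eq:variation}, the convergence is weak in $H^1_{\rm loc}$ and holds in $C^1_{\rm loc}(\{\bu^{\bar\tau}\ne0\})$. The claim follows from the continuity of the forms.

Consider the set of $\fp\in\mathbf S$ at distance less than $\eta$ from $\bar\fp$ such that $J_\tau-J_{\bar\tau}$ has norm less than $\eta$ on $V$. It is open in the second countable topology generated by $\fp$ and the partial derivatives $\partial_{\tau_j}\bu^\tau\in L^2(\Omega)$. Countably many such sets therefore cover $\mathbf S$.

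Split each of them according to a radius $1/i\le\eta$ within which $\|\bu^{\tau+\sigma}-\bu^\tau-J_\tau\sigma\|_{L^2}\le\eta|\sigma|$ for $\sigma\in V$. Split it again by small cubes in the finitely many coordinates on which $V$ is supported. We obtain countably many Borel sets $\mathbf S'$ with the following property. If $\fp,\tilde\fp\in\mathbf S'$ and $\sigma=\tilde\tau-\tau\in V_\ell$, then \eqref{eq:start} holds.

Projections of Borel sets are measurable. By Fubini's theorem, it suffices to show that the projection of $\mathbf S'$ meets each translate of $V$ in a Lebesgue null set. Fix such a translate, and consider only $\fp,\tilde\fp\in\mathbf S'$ that lie over it. Constants may now depend on $\mathbf S'$.

\emph{Step 3. Transparent points.} Let $|x-\tilde x|\le r$, with $r$ small, and let $\sigma\ne0$. By \eqref{eq:shift}, Lemma~\ref{lem:three} applies at the center $x$ for all scales $e^{-i}$ with $t\le i\le\log(\delta_1/r)$. Starting from \eqref{eq:start}, we obtain $H(i)\ge c|\sigma|^2r^{-2\gamma}$ for the last such $i$. On the other hand, $H(i)\le C$ by the quadratic growth of both solutions. Hence $|\sigma|\le Cr^\gamma$.

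Cover $\Omega$ by $Cr^{-n}$ sets of diameter $r$. The $(n+1)$-dimensional measure of the corresponding parameters is at most $Cr^{\gamma(n+1)-n}$. This tends to zero, because $\gamma(n+1)>n$.

\emph{Step 4. Flat points.} Choose an $r^\gamma$-net for the parameters $(\nu,\be_+,\be_-)$ of $\cU$. For each point of the net, cover $\Omega$ by boxes of side $r^{1+\gamma}$ in the direction $\nu$ and side $r$ in the other directions. This divides the pairs $(x,\bU)$ into at most
\[
Cr^{-\gamma(n+2m-3)}\,r^{-n-\gamma}
\]
cells. If $\fp$ and $\tilde\fp$ lie in the same cell, then for $r\le|y|\le1/(2k)$,
\[
|\widetilde\bU(y+x-\tilde x)-\bU(y)|\le C(r^\gamma|y|^2+r^{1+\gamma}|y|)\le C|y|^{2+\gamma}.
\]
Both $\bu^\tau(x+y)$ and $\bu^{\tilde\tau}(x+y)$ are therefore within $C|y|^{2+\gamma}$ of $\bU(y)$. By Remark~\ref{rem:admissible}, $\bw$ is admissible on $(r,\rho_k)$, with $\rho_k$ independent of $r$. Proposition~\ref{prop:mono}(i), with $t_0=t$ and $t_1=|\log r|-2$, and \eqref{eq:start} give
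\[
|\sigma|\le Cr^{2+\gamma-\ell}\qquad\text{if }\sigma\in V_\ell,\quad\ell=1,2 .
\]
The parameters belonging to one cell thus form a set of diameter at most $Cr^\gamma$, which meets each line parallel to $V_1$ in a set of diameter at most $Cr^{1+\gamma}$. Its $q$-dimensional measure is at most $Cr^{\gamma q+1}$. The sum over all cells is at most
\[
Cr^{\gamma(2n+2m-2)+1-\gamma(n+2m-2)-n}=Cr^{\gamma n+1-n}=Cr^{1/2}.
\]
Letting $r\to0$ completes the proof of (ii).

\emph{Step 5. Proof of \emph{(i)}.} For density, apply (ii) with smooth $\bh_j$ such that $\sum_j\|\bh_j\|_{C^{j}}$, and also $\sum_j\|\bh_j\|_{C^k}$ if $k<\infty$, is arbitrarily small. For openness, let $\bg_j\to\bg$ in $C^k(\partial\Omega;K)$, and let $x_j$ be singular for $\bu^{\bg_j}$. A subsequence converges to a zero $x\in\Omega$ of $\bu^{\bg}$. The inequalities $W(\bu^{\bg_j},x_j,r)\ge\alpha_n$ pass to the limit, so $x$ is singular by Lemma~\ref{lem:class}. Finally, a free boundary consisting of regular points is real analytic by \cite{ASUW15,FK24}, and it is compact because $\bg$ does not vanish.
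\end{proof}

\section{Stable singularities}\label{sec:stable}

We now drop the cone condition. The zero set then splits into
\[
Z_0(\bu)=\{\bu=0,\ D\bu=0\}\qquad\text{and}\qquad Z_1(\bu)=\{\bu=0,\ D\bu\ne0\}.
\]
We show that $Z_1$ can approach $Z_0$ only at singular points, and then use the degree to force this to happen.

\begin{lemma}\label{lem:Z1}
Let $\bu_j\to\bu$ be solutions converging in $C^1_{\rm loc}$, and let $y_j\in Z_1(\bu_j)$ converge to an interior point $y$ of the domain. Then $y$ is neither an interior point of $\{\bu=0\}$ nor a regular point of $\bu$.
\end{lemma}

\begin{proof}
By the nondegeneracy in (R2), $\bu_j$ eventually vanishes on each compact subset of the interior of $\{\bu=0\}$. This proves the first assertion.

Suppose that $y$ is regular. Nondegeneracy, applied to the rescalings at $y$, shows that $y$ lies in the closure of this interior. Hence $r_j=\dist(y_j,Z_0(\bu_j))\to0$. The distance is attained at a free boundary point $x_j$. For fixed $R>0$ and small $\rho>0$, (R2) gives
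\[
\tfrac12\alpha_n\le W(\bu_j,x_j,Rr_j)\le W(\bu,y,\rho)+o(1).
\]
Since $W(\bu,y,0+)=\alpha_n/2$, a subsequence of $(\bu_j)_{x_j,r_j}$ converges to a homogeneous solution of energy $\alpha_n/2$, that is, to a half-space solution. The points $(y_j-x_j)/r_j$ subconverge to a point of the closed half-space on which it vanishes. Nondegeneracy then gives $\dist(y_j,Z_0(\bu_j))=o(r_j)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Write $x=(y,z)\in\R^m\times\R^{n-m}$. Let $\mathcal G_R$ be the set of $\bg\in C^2(\partial B_R;\R^m)$ with $\|\bg-y/R\|_{C^1}<1/(2R)$. Since $m\ge2$, the tangential derivative of such a map never vanishes.

\emph{Step 1. A separating disc.} We claim that, for large $R$, we have $Z_1(\bu^{\bg})\cap\{z=0\}=\emptyset$ for all $\bg\in\mathcal G_R$. Suppose that there are such zeros $x_j$ with $R_j\to\infty$. The solutions are bounded by $2$, so nondegeneracy gives $\dist(x_j,\partial B_{R_j})\le2\sqrt n$. Move the nearest boundary point to the origin by a rigid motion. A subsequence of the solutions converges, locally uniformly up to the boundary, to a bounded solution in $\{x_n>0\}$ whose boundary value is a constant unit vector $\be$. By \eqref{eq:kato} and the maximum principle for bounded subharmonic functions, this solution is $\frac12(\sqrt2-x_n)_+^2\be$. Each of its zeros is regular or interior to the zero set. This contradicts Lemma~\ref{lem:Z1}.

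\emph{Step 2. The degree.} Fix such an $R$, and suppose that $\bu=\bu^{\bg}$ has no singular points for some $\bg\in\mathcal G_R$. Since $\bu\in C^1(\overline B_R)$ and $D\bu\ne0$ on $\partial B_R$, the set $Z_0$ is compact in $B_R$. By Lemma~\ref{lem:Z1} with $\bu_j=\bu$, the set $Z_1\subset\overline B_R$ is compact as well. Choose an open set $O$ with $Z_0\subset O\Subset B_R\setminus Z_1$.

The map $\bu$ has no zeros on $\partial O$. Hence the Brouwer degree of $\bu(\cdot,z)$ at $0$ on the slice $\{y:(y,z)\in O\}$ does not depend on $z$. It is zero, since the slice is empty for $|z|\ge R$. By Step~1, however, the slice $z=0$ contains all zeros of $\bu(\cdot,0)$ in $\{|y|\le R\}$. Its degree therefore equals that of $\bg(\cdot,0)$ on $\{|y|=R\}$, which is one. This contradiction proves the theorem.
\end{proof}

\end{document}
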